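\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\CC}{{\mathbb{C}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Surface waves that are eigenfunctions]{Edge waves and Rayleigh waves that are true eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Eigenfunctions, quasimodes, free plate, edge waves, Rayleigh waves, quantum unique ergodicity}
\subjclass[2020]{35P20, 58J51, 74J15, 74K20}

\begin{abstract}
A free plate carries flexural waves along its edge, and an elastic solid carries Rayleigh waves along its surface. On a bounded body these waves give quasimodes of infinite order. Their frequencies lie among the far more numerous frequencies of bulk vibrations, so it does not follow that any eigenfunction is localized at the boundary.

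We prove that for every smooth free plate, and all Poisson ratios outside a set of Hausdorff dimension zero, each high frequency eigenfunction is either a pure edge mode or a pure bulk mode, and the edge modes obey the Weyl law of the boundary. In particular, quantum unique ergodicity fails whatever the shape of the plate. We obtain the same result for Rayleigh waves on any smooth isotropic solid, for almost every stiffness of an elastic support, and in the traction-free case for almost every Poisson ratio below $-2/7$.
\end{abstract}

\maketitle

\section{Introduction}
A free plate is a bounded domain $\Omega\subset\RR^2$ with smooth boundary, together with the self-adjoint realization $L_t$ of $\Delta^2$ given by the quadratic form
\begin{equation}\label{plate}
q_t(u)=\int_\Omega (1-t)|D^2u|^2+t|\Delta u|^2,\qquad u\in H^2(\Omega).
\end{equation}
The number $t\in(-1,1)$ is the Poisson ratio of the material. The spectrum of $L_t$ is discrete, and we write its eigenvalues as $\lambda^4$.

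When $\Omega$ is a half-plane and $t\neq0$, Konenkov \cite{Ko} found waves that travel along the edge and decay exponentially away from it. They are the analogue for plates of Rayleigh's surface waves \cite{Ra}. We show in this paper that on a bounded plate of any shape these waves are, as a rule, actual eigenfunctions.

Surface waves on curved boundaries are well understood at the level of \emph{quasimodes}, that is, approximate solutions of the eigenvalue equation. Taylor \cite{Ta} explained Rayleigh waves as propagation of singularities in the elliptic region of the boundary. Quasimodes with error $O(\lambda^{-\infty})$ were constructed by Cardoso--Popov \cite{CP} and Stefanov \cite{St}, and for anisotropic media by Hansen \cite{Han}. For plates, Cherednichenko \cite{Ch} gave boundary layer expansions of edge waves and applied them to bounded smooth domains; see Bogomolny--Hugues \cite{BH} for the semiclassical theory. Surface waves contribute to the second term of Weyl's law \cite{SaV}, \cite{CFLV}, and outside an obstacle they produce resonances, which were counted by Sj\"ostrand--Vodev \cite{SjV}. However, as Arnold \cite{Ar} pointed out, a quasimode need not resemble any mode. To our knowledge, eigenfunctions concentrating on surface waves have been obtained for these problems only when variables can be separated, as in a disc or a ball.

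The question bears on \emph{quantum unique ergodicity} (QUE), the property that the full sequence of normalized eigenfunctions equidistributes in phase space. QUE requires in particular that the measures $|u|^2dx$ tend to the uniform probability measure on $\Omega$. Our main result is

\begin{theorem}\label{main}
Let $\Omega\subset\RR^2$ be any bounded domain with smooth boundary. For almost every $t\in(-1,1)$, the operator $L_t$ has a sequence of normalized eigenfunctions, with $\lambda\to\infty$, that are $O(\lambda^{-\infty})$ on every compact subset of $\Omega$. In particular $L_t$ is not QUE.
\end{theorem}

Nothing is assumed about the billiard flow. A more precise statement, which classifies all high frequency eigenfunctions, is Theorem~\ref{strong} below. Rayleigh waves on elastic solids are treated in the appendix.

Let us explain why quasimodes do not suffice. If $\|w\|=1$ and $\|(L_t-\lambda^4)w\|\le\lambda^{-2N}$, the spectral theorem places $w$ within $\lambda^{-N}$ of the span of the eigenfunctions with eigenvalues in
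$$[\lambda^4-\lambda^{-N},\ \lambda^4+\lambda^{-N}].$$
The remainder in Weyl's law allows on the order of $\lambda$ eigenvalues in this interval, however large $N$ is. If some of them come from bulk vibrations, the eigenfunctions may be mixtures, each carrying only a small part of $w$. One must therefore show that edge and bulk eigenvalues do not come extremely close to each other.

For this we use the parameter variation argument of Hassell \cite{Ha}, who proved that almost every stadium is not QUE by bounding the time that moving eigenvalues spend near a quasi-eigenvalue. That argument was used by Gomes \cite{Go} to separate regular from chaotic eigenfunctions of mushroom billiards, by Gomes--Hassell \cite{GH} for KAM tori, and by Li--Zworski \cite{LZ} for bouncing ball modes. Here the domain and the differential operator stay fixed, since $t$ enters only the boundary condition. Two further ingredients are needed. One is a formula for the speed of an eigenvalue that holds for every eigenfunction, with no exceptional subsequence. The other is a comparison operator all of whose eigenvalues move slowly.

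\begin{remark}
At $t=0$ there is no edge wave. We do not know whether any other value of $t$ has to be excluded.
\end{remark}

\section{The variational formula}\label{var}
We use notation that will also serve in the appendix. Let $\Omega\subset\RR^d$ be a bounded domain with smooth boundary $Y$, and let $\Delta_Y\ge0$ be the Laplacian of $Y$. Let $q_t$ be a nonnegative form on $H^m(\Omega;\CC^\ell)$, given by the integral of a constant coefficient Hermitian form in the derivatives of order $m$. We assume that $q_t$ is affine in $t$, write $q'=\partial_tq_t$, and let $L_t$ be the associated operator. For the plate, $d=m=2$ and $\ell=1$.

For $(y,\eta)\in T^*Y$, replace the tangential derivatives at $y$ in the integrand by $i\eta$ and the inward normal derivative by $\partial_r$, and integrate over $r>0$. This gives a form $a_t=a_t(y,\eta)$ on $V=H^m(\RR_+;\CC^\ell)$, which we also regard as a map $V\to V^*$. Put $V_0=H^m_0(\RR_+;\CC^\ell)$. Unmarked norms are $L^2$ norms. We need the following properties, with constants locally uniform in $t$ and $\eta$.

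\begin{itemize}
\item[(H1)] $q_t(u)+\|u\|^2\asymp\|u\|_{H^m}^2$ and $a_t(f)+\|f\|^2\asymp\|f\|_V^2$. For $f\in V_0$ we have $a_t(f)\ge|\eta|^{2m}\|f\|^2$.
\item[(H2)] The self-adjoint operator on $L^2(\RR_+)$ defined by $a_t$ has no eigenvalue if $\eta=0$. If $\eta\ne0$ it has exactly one, which is simple and equals $\gamma(t)|\eta|^{2m}$ with $0<\gamma(t)<1$. The normalized eigenfunction $e$ can be chosen smooth in $(t,y,\eta)$ and exponentially decaying with all its derivatives. It satisfies $|e(0)|^2=c(t)|\eta|$ with $c(t)>0$.
\end{itemize}

Since $V_0$ has finite codimension in $V$, (H1) shows that the spectrum of $a_t$ below $|\eta|^{2m}$ is discrete. By (H2) it consists of the single point $\gamma|\eta|^{2m}$.

\begin{lemma}\label{konenkov}
For $0<|t|<1$ the form \eqref{plate} satisfies {\rm (H1)} and {\rm (H2)}, and $\gamma'(t)\ne0$.
\end{lemma}

\begin{proof}
The integrand is at least $(1-|t|)|D^2u|^2$, and $a_t(f)=\|f''-|\eta|^2f\|^2$ on $V_0$. This gives (H1), and shows that any eigenvalue $z$ is positive. The rest is Konenkov's calculation. By scaling take $|\eta|=1$. The eigenvalue problem is
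$$(\partial_r^2-1)^2f=zf,\qquad f''(0)=tf(0),\qquad f'''(0)=(2-t)f'(0).$$
Put $b_\pm=(1\pm\sqrt z)^{1/2}$. If $z\ge1$, the only decaying solution is $e^{-b_+r}$, which violates the first boundary condition. The case $\eta=0$ is excluded in the same way. If $0<z<1$, a combination of $e^{-b_\pm r}$ satisfies both conditions exactly when
$$b_+(1-t-\sqrt z)^2=b_-(1-t+\sqrt z)^2.$$
In terms of $p=b_+b_-=\sqrt{1-z}$ this reads $p^2+2(1-t)p=t^2$, which has exactly one root in $(0,1)$. So $\gamma=1-p^2$. The eigenfunction is a multiple of $(b_+^2-t)e^{-b_-r}-(b_-^2-t)e^{-b_+r}$, which is nonzero at $r=0$. Finally $p'=(p+t)/(p+1-t)$, and $p=-t$ would force $t(1-t)=0$.
\end{proof}

We shall use the standard variational formula \cite[Chapter VII]{Ka}. Suppose that $M_t$ is self-adjoint with compact resolvent, and is defined by a closed semibounded form that is affine in $t$ and has a fixed domain. Then its ordered eigenvalues $\mu_j(t)$ are continuous and piecewise analytic. Away from isolated values of $t$,
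\begin{equation}\label{HF}
\mu_j'(t)=\langle (\partial_tM_t)u,u\rangle
\end{equation}
for a normalized eigenfunction $u$ with eigenvalue $\mu_j(t)$. For $L_t$ the right hand side is $q'(u)$. In the case of the plate, integration by parts gives
\begin{equation}\label{null}
q'(u)=\int_\Omega|\Delta u|^2-|D^2u|^2=0\qquad\text{for }u\in H^2_0(\Omega).
\end{equation}
On the half-line, differentiating the isolated eigenvalue gives $(\partial_ta_t)(e)=\gamma'|\eta|^{2m}$.

We say that \emph{the spectrum of $L_t$ splits} if all but finitely many of its eigenspaces can be divided into two classes, whose elements we call edge modes and bulk modes, with the following properties. Here $u$ is a normalized eigenfunction with eigenvalue $\lambda^{2m}$, and the estimates are uniform as $\lambda\to\infty$.

\begin{itemize}
\item[(i)] An edge mode is $O(\lambda^{-\infty})$, with all its derivatives, on compact subsets of $\Omega$, and $\lambda^{-1}\|u\|^2_{L^2(Y)}\to c\,\gamma^{-1/2m}>0$.
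\item[(ii)] A bulk mode satisfies $\lambda^{-1}\|u\|_{L^2(Y)}^2\to0$. Moreover, for some fixed $\epsilon>0$, the component of $u|_Y$ in the spectral subspace $|\sqrt{\Delta_Y}-\gamma^{-1/2m}\lambda|\le\epsilon\lambda$ is $O(\lambda^{-\infty})$.
\item[(iii)] The number of edge eigenvalues up to $\lambda^{2m}$, with multiplicity, is asymptotic to the number of eigenvalues of $\gamma\Delta_Y^m$ up to $\lambda^{2m}$.
\end{itemize}

Theorem~\ref{main} is contained in the following result.

\begin{theorem}\label{strong}
Let $\Omega\subset\RR^2$ be a bounded domain with smooth boundary. For all $t\in(-1,1)$ outside a set of Hausdorff dimension zero, the spectrum of the free plate splits. In particular, the number of edge eigenvalues up to $\lambda^4$ is asymptotic to $\pi^{-1}\gamma(t)^{-1/4}|\partial\Omega|\,\lambda$.
\end{theorem}

\section{The main idea}
We first describe the proof informally. An edge wave with eigenvalue $E=\lambda^4$ has wavenumber $\gamma^{-1/4}\lambda$ along the boundary, while bulk waves have tangential wavenumber at most $\lambda$. In between, the boundary problem is elliptic. An eigenfunction can therefore be cut into an edge part $Xu$ and a bulk part $(1-X)u$, each of which solves the equation up to $O(\lambda^{-\infty})$.

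The two parts respond differently to a change in $t$. The bulk part has almost no mass within a wavelength of the boundary, so by \eqref{null} it hardly contributes to \eqref{HF}. The edge part contributes as it would on a half-plane. Thus
$$E^{-1}\,dE/dt=(\gamma'/\gamma)\,\|Xu\|^2+o(1).$$
Edge eigenvalues should then sweep quickly past bulk eigenvalues, leaving little time for mixing.

As it stands this is circular. A mixed eigenfunction has an intermediate speed, and we cannot speak of edge and bulk eigenvalues until mixing has been excluded. We avoid the difficulty by subtracting from $L_t$ a multiple of $(t-t_0)X$, chosen to cancel the motion of the edge waves. All the eigenvalues of the new operator in a given window are slow, whether or not its eigenfunctions are mixed. A mixed eigenfunction of $L_t$ produces two of these slow eigenvalues whose difference equals a prescribed, rapidly varying function of $t$. For each pair of eigenvalues this can happen only on a very short interval.

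\section{Edge and bulk parts of an eigenfunction}\label{parts}
In this section we assume only (H1) and (H2) near a fixed parameter $t_0$.

Let $h>0$ be small. Put $\|u\|_+^2=\sum_{|\alpha|\le m}\|(h\partial)^\alpha u\|^2$, and let $\|\cdot\|_-$ be the dual norm on $H^m(\Omega)^*$. We regard $h^{2m}L_t$ as a map from $H^m(\Omega)$ to this dual space, so that the boundary condition is part of the equation. By (H1) and interpolation,
\begin{equation}\label{coercive}
h^{2m}q_t(u)+\|u\|^2\asymp\|u\|_+^2.
\end{equation}

On a fixed collar of $Y$ use normal coordinates $(y,x)$, where $x$ is the distance to $Y$, and write the volume element as $J\,dy\,dx$. We identify a function $u$ supported in the collar with the function $(hJ)^{1/2}u(y,hr)$ on the cylinder $Y\times\RR_+$. This preserves the $L^2$ norm, and $\|\cdot\|_+$ becomes equivalent to the norm formed from $h\partial_y$ and $\partial_r$. Let $A_t$ be the operator on the cylinder obtained by freezing the coefficients of the form $h^{2m}q_t$ at $x=0$. It is a semiclassical differential operator on $Y$ with operator-valued principal symbol $a_t(y,\eta)$. For $w$ supported in the inner half of the collar,
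\begin{equation}\label{freeze}
\|(h^{2m}L_t-A_t)w\|_-\le C\big(\|xw\|_++h\|w\|_+\big).
\end{equation}
The same estimate holds for the $t$-derivatives of these operators.

We use the semiclassical calculus on $Y$ \cite[Chapter 14]{Zw}. Its composition, adjoint and boundedness theorems hold for symbols with values in bounded operators between Hilbert spaces \cite[Appendix A]{Te}. We say that $w$ has \emph{frequencies in $K$} if it lies in the spectral subspace of $h\sqrt{\Delta_Y}$ for $K$. For such $w$, with $K$ compact, $\|w\|_+\asymp\|w\|_{L^2(Y;V)}$, and symbols may be cut off outside a neighbourhood of $\{|\eta|\in K\}$. The following form of G\aa rding's inequality carries estimates from the half-line to the cylinder.

\begin{lemma}\label{garding}
Let $W$ be $V$ or $V_0$, let $K\subset[0,\infty)$ be compact, and let $b(y,\eta)$ be a smooth family of bounded Hermitian forms on $W$. Suppose that
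$$b(f)\le C_0\|(a_t-z)f\|_{W^*}^2\qquad\text{for } f\in W,\ |\eta|\in K.$$
Then for $w\in L^2(Y;W)$ with frequencies in $K$,
$$\operatorname{Re}\langle\Op_h(b)w,w\rangle\le C_KC_0\|(A_t-z)w\|_-^2+o(1)\|w\|_+^2,\qquad h\to0.$$
This is uniform when $t$, $z$ and $b$ range over compact families.
\end{lemma}

\begin{proof}
For $\epsilon>0$, the form $C_0\|(a_t-z)f\|^2_{W^*}-b(f)+\epsilon\|f\|_W^2$ is uniformly positive for $|\eta|$ near $K$. It therefore has a smooth square root there. Quantizing the square root gives
$$\operatorname{Re}\langle\Op_h(b)w,w\rangle\le C_0\|(A_t-z)w\|^2_{L^2(Y;W^*)}+(C\epsilon+O_\epsilon(h))\|w\|_+^2.$$
Up to $O(h^\infty)\|w\|_+$, the function $(A_t-z)w$ has frequencies in a fixed neighbourhood of $K$. To that accuracy its norm on the right is at most a constant times $\|(A_t-z)w\|_-$.
\end{proof}

By a \emph{cutoff} we mean an operator $B=\psi(x)\chi(h\sqrt{\Delta_Y})$, where $\psi$ and $\chi$ are smooth, compactly supported and $[0,1]$-valued, $\psi$ is supported in the collar, and $\chi$ is constant near $0$. We abbreviate it to $\psi\chi$. Cutoffs are self-adjoint, commute with each other, and are bounded for $\|\cdot\|_\pm$ uniformly in $h$. Write $\psi\prec\psi^\sharp$ if $\psi^\sharp=1$ near $\supp\psi$, and $B\prec B^\sharp$ if this holds for both factors. As maps from $\|\cdot\|_+$ to $\|\cdot\|_-$,
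\begin{equation}\label{comm}
\begin{gathered}
{}[h^{2m}L_t,B]=O(h),\\
(1-B^\sharp)L_tB,\ \ BL_t(1-B^\sharp)=O(h^\infty)\quad\text{if }B\prec B^\sharp.
\end{gathered}
\end{equation}

Let $k_0=\gamma(t_0)^{-1/2m}>1$. Fix $\chi_0\prec\chi_1\prec\chi_2$, supported in $(1,\infty)$ and equal to $1$ near $k_0$. For a small $\rho>0$, take $\psi_0\prec\psi_1\prec\psi_2$, supported in $[0,\rho)$ and equal to $1$ near $0$. Put $X_i=\psi_i\chi_i$ and $X=X_1$. We study solutions of
\begin{equation}\label{P}
Pu:=(h^{2m}L_t-sX-z)u=0,\qquad\|u\|=1,\qquad |t-t_0|,\ |s|,\ |z-1|\le\delta.
\end{equation}
We take $\delta$ so small that $k^{2m}>1+3\delta$ for $k\in\supp\chi_2$, and that $\chi_0=1$ near every $k$ with $|\gamma(t)k^{2m}-1|\le2\delta$. By \eqref{coercive}, $\|u\|_+=O(1)$. Set
$$u_e=Xu,\qquad u_b=u-Xu.$$
The sign $\equiv$ denotes equality up to $O(h^\infty)$, measured in $\|\cdot\|_+$ for functions and in $\|\cdot\|_-$ for equations. All estimates are uniform over solutions of \eqref{P}.

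\begin{lemma}\label{split}
If $\rho$ and $\delta$ are small enough, then $\psi\chi_1u\equiv0$ for every fixed $\psi$ supported in $(0,\rho)$, and $X_0u\equiv X_1u\equiv X_2u$. Moreover
\begin{equation}\label{quasi}
\begin{gathered}
Xu_e\equiv u_e,\qquad (h^{2m}L_t-z-s)u_e\equiv0,\\
Xu_b\equiv0,\qquad (h^{2m}L_t-z)u_b\equiv0,
\end{gathered}
\end{equation}
and both $\langle u_e,u_b\rangle$ and $q'(u_e,u_b)$ are $O(h^\infty)$.
\end{lemma}

\begin{proof}
Choose an open set $U_1\Subset(1,\infty)\setminus\{k_0\}$ containing $\supp\chi_2\cap\supp(1-\chi_0)$, and an open set $U_2\Subset(1,\infty)$ containing $\supp\chi_2$. By (H1) and (H2), $a_{t_0}-1$ is invertible from $V$ to $V^*$ when $|\eta|\in\overline U_1$, and from $V_0$ to $V_0^*$ when $|\eta|\in\overline U_2$.

Say that $B=\psi\chi$ has type 1 if $\supp\chi\subset U_1$ and $\supp\psi\subset[0,\rho)$, and type 2 if $\supp\chi\subset U_2$ and $\supp\psi\subset(0,\rho)$. For either type, Lemma~\ref{garding} with $b=\|\cdot\|_V^2$, followed by \eqref{freeze}, gives for small $h$
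$$\|Bu\|_+\le C\|(A_{t_0}-1)Bu\|_-\le C\|PBu\|_-+C(\rho+\delta+h)\|Bu\|_+.$$
The constants do not depend on $\rho$ or $\delta$, which we choose so that the last term can be absorbed. Since $PBu=[P,B]u$, \eqref{comm} now gives
$$\|Bu\|_+\le C_Bh\|B^\sharp u\|_++O(h^\infty)$$
for any $B^\sharp\succ B$ of the same type. By induction on the power of $h$, $Bu\equiv0$ for every cutoff of either type. This proves the first assertion. The second follows because
$$X_i-X_0=\psi_i(\chi_i-\chi_0)+(\psi_i-\psi_0)\chi_0$$
is the sum of a cutoff of each type.

Next, $Xu_e\equiv XX_0u=X_0u\equiv u_e$, and hence $Xu_b\equiv0$. By \eqref{comm},
$$Pu_e\equiv PX_0u\equiv XPX_0u\equiv XPX_2u\equiv XPu=0.$$
Thus $Pu_b\equiv0$ as well, and \eqref{quasi} follows. For the last assertion replace $u_e$ by $X_0u$. Then use $(1-X)X_0=0$, and \eqref{comm} for two values of $t$.
\end{proof}

From now on $\rho$ is fixed. We remain free to decrease $\delta$.

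\begin{lemma}\label{bulk}
The part of the norm $\|u_b\|_+$ that comes from the layer $\{x<2h\}$ is $o(1)$.
\end{lemma}

\begin{proof}
Let $\zeta\in C_c^\infty([0,2))$ equal $1$ on $[0,1]$. We first prove an inequality on the half-line. Given a compact set $K$ and $\epsilon>0$, there is a $C_\epsilon$ such that
\begin{equation}\label{compact}
\|f\|^2_{H^m(0,2)}\le\epsilon\|f\|_V^2+C_\epsilon\Big(\|(a_t-z)f\|_{V^*}^2+\chi_1(|\eta|)^2\|f\|_V^2\Big)
\end{equation}
for $f\in V$, $|\eta|\in K$, and $t,z$ as in \eqref{P}. Otherwise there are parameters converging to some $(t,z,y,\eta)$, and $f_n$ with $\|f_n\|_V=1$ and $\|f_n\|^2_{H^m(0,2)}\ge\epsilon$, such that $(a_t-z)f_n\to0$ in $V^*$ and $\chi_1(|\eta|)=0$. By (H2) and the choice of $\delta$, $z$ is not an eigenvalue of $a_t(y,\eta)$. So $f_n\to0$ weakly in $V$, and strongly in $H^{m-1}$ on bounded intervals. With $\zeta_2=\zeta(r/2)$, it follows that
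$$(a_t-z)(\zeta_2f_n,\zeta_2f_n)=(a_t-z)(f_n,\zeta_2^2f_n)+o(1)\to0.$$
By (H1), $\zeta_2f_n\to0$ in $V$, which is a contradiction.

Now fix $R\ge2$ and put $w=\zeta(r/R)u_b$. Commuting $\zeta(r/R)$ with the operator costs $O(1/R)$. So \eqref{quasi} and \eqref{freeze} give
\begin{equation}\label{w}
\|w\|_+\le C,\qquad\|(A_t-z)w\|_-\le C/R+o(1),\qquad\chi_1w\equiv0,
\end{equation}
with $C$ independent of $R$. Let $\chi$ be compactly supported and equal to $1$ on $[0,k_1]$, and write $w_1=\chi w$, $w_2=w-w_1$. Both parts satisfy \eqref{w}, since $[A_t,\chi]=O(h)$.

We have $\|w_2\|\le Ck_1^{-1}\|w_2\|_+$. For a fixed large $k_1$, \eqref{coercive} and \eqref{freeze} therefore give $\|w_2\|_+\le C/R+o(1)$. For $w_1$ we use \eqref{compact} and Lemma~\ref{garding}, with $K=\supp\chi$, to obtain
$$\|w_1\|^2_{L^2(Y;H^m(0,2))}\le C\epsilon+C'_\epsilon R^{-2}+o(1).$$
As $w_1$ has bounded frequencies, this also controls its semiclassical tangential derivatives on $\{r<2\}$. Let $h\to0$, then $R\to\infty$, then $\epsilon\to0$.
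\end{proof}

\begin{proposition}\label{speed}
There is a $u_0\in H_0^m(\Omega)$ with $\|u_b-u_0\|_+=o(1)$, and
\begin{align}
h^{2m}q'(u)&=\frac{\gamma'(t)}{\gamma(t)}\,(z+s)\,\|u_e\|^2+h^{2m}q'(u_0)+o(1),\label{vel}\\
h\|u\|^2_{L^2(Y)}&=c(t)\Big(\frac{z+s}{\gamma(t)}\Big)^{1/2m}\|u_e\|^2+o(1).\label{trace}
\end{align}
\end{proposition}

\begin{proof}
Take $u_0=(1-\zeta(x/h))u_b$. By Lemma~\ref{bulk}, $\|u_b-u_0\|_+=o(1)$, and so $h\|u_b\|^2_{L^2(Y)}=o(1)$. The cross term $q'(u_e,u_b)$ is negligible by Lemma~\ref{split}. It remains to evaluate the two left hand sides on $u_e$.

Put $z_1=z+s$. The first assertion of Lemma~\ref{split} shows that $\|xu_e\|_+=o(1)$. Hence $\|(A_t-z_1)u_e\|_-=o(1)$, by \eqref{freeze} and \eqref{quasi}. For $|\eta|\in\supp\chi_1$, write $f\in V$ as $\langle f,e\rangle e+f^\perp$. The spectrum of $a_t$ on $e^\perp$ lies in $[|\eta|^{2m},\infty)$, so
\begin{equation}\label{perp}
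\|f^\perp\|_V+|\langle f,e\rangle|\,\big|\gamma|\eta|^{2m}-z_1\big|\le C\|(a_t-z_1)f\|_{V^*}.
\end{equation}
Let $b(f)$ be either of the forms
$$(\partial_ta_t)(f)-\frac{\gamma'}{\gamma}z_1\|f\|^2,\qquad |f(0)|^2-c\,\Big(\frac{z_1}{\gamma}\Big)^{1/2m}\|f\|^2.$$
In both cases $|b(e)|\le C|\gamma|\eta|^{2m}-z_1|$. Thus \eqref{perp} gives
$$|b(f)|\le C\|f\|_V\|(a_t-z_1)f\|_{V^*}\le\epsilon\|f\|_V^2+C_\epsilon\|(a_t-z_1)f\|^2_{V^*}.$$
Applying Lemma~\ref{garding} to $\pm b-\epsilon\|\cdot\|_V^2$, we find $\operatorname{Re}\langle\Op_h(b)u_e,u_e\rangle=o(1)$. Together with the $t$-derivative of \eqref{freeze}, this gives \eqref{vel} and \eqref{trace}.
\end{proof}

\section{Proof of Theorem~\ref{strong}}\label{proof}
A countable union of sets of dimension zero has dimension zero. It is therefore enough to treat a small compact interval $I$ centred at an arbitrary $t_0\ne0$. We take $h=1/n$, with $n$ a large integer.

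\emph{Step 1. The comparison operator.} Let $v=\gamma'(t_0)/\gamma(t_0)$, which is nonzero by Lemma~\ref{konenkov}, and put
\begin{equation}\label{M}
M_t=h^{2m}L_t-s(t)X,\qquad s(t)=v(t-t_0).
\end{equation}
Choose $I$ so that $|t-t_0|\le\delta$ and $|s(t)|\le\delta/4$ on $I$. Let $\mu_j(t)$ be the ordered eigenvalues of $M_t$. By \eqref{coercive} and the minimax principle, only those with $j\le Cn^d$ can be smaller than $2$.

Suppose that $z=\mu_j(t)$ lies in $[1-\delta,1+\delta]$. Its eigenfunctions solve \eqref{P}, and $\langle Xu,u\rangle\equiv\|u_e\|^2$. By \eqref{HF} and \eqref{vel},
\begin{equation}\label{mudot}
\mu_j'(t)=\Big(\frac{\gamma'(t)}{\gamma(t)}(z+s)-v\Big)\|u_e\|^2+h^{2m}q'(u_0)+o(1).
\end{equation}
The first term is $O(\delta)$, and the second vanishes by \eqref{null}. For small $\delta$ and large $n$ we conclude that $|\mu_j'|\le|v|/4$.

Let $\tilde\mu_j(t)$ be the point of $[1-\delta,1+\delta]$ nearest to $\mu_j(t)$. Then $\tilde\mu_j$ is Lipschitz on all of $I$, with constant $|v|/4$. Consequently each function
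\begin{equation}\label{F}
F_{jk}(t)=\tilde\mu_j(t)-\tilde\mu_k(t)-s(t)
\end{equation}
is monotone on $I$, with $|F_{jk}'|\ge|v|/2$ almost everywhere.

\emph{Step 2. Mixed eigenfunctions are rare.} Fix $N$. Let $G_{n,N}$ be the set of $t\in I$ for which $h^{2m}L_t$ has a normalized eigenfunction $u$, with eigenvalue $z$, such that
$$|z-1|\le\delta/4,\qquad\|u_e\|>h^N,\qquad\|u_b\|>h^N.$$
For such $t$, \eqref{quasi} with $s=0$ gives
$$(M_t-z)u_b\equiv0,\qquad(M_t-z+s(t))u_e\equiv0.$$
Expanding in eigenfunctions of $M_t$ and using \eqref{coercive}, we have, for bounded $\mu$,
$$\min\big(1,\dist(\mu,\spec M_t)\big)\,\|w\|\le C\|(M_t-\mu)w\|_-.$$
Hence there are $j,k\le Cn^d$ with $\mu_j(t)=z+O(h^\infty)$ and $\mu_k(t)=z-s(t)+O(h^\infty)$. Both numbers lie in $[1-\delta,1+\delta]$, so $F_{jk}(t)=O(h^\infty)$.

By Step 1, for every $A$ the set $G_{n,N}$ is covered by $Cn^{2d}$ intervals of length $C_{A,N}n^{-A}$. For any $\alpha>0$ the series $\sum_n n^{2d-A\alpha}$ converges when $A$ is large. It follows that
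$$Z=\bigcup_N\ \limsup_{n\to\infty}G_{n,N}$$
has Hausdorff dimension zero.

\emph{Step 3. The two classes.} Fix $t\in I\setminus Z$. For the normalized eigenfunctions with $|z-1|\le\delta/4$ we now have $\min(\|u_e\|,\|u_b\|)=O(h^\infty)$, uniformly. By \eqref{quasi} and \eqref{coercive}, the smaller part is also $O(h^\infty)$ in $\|\cdot\|_+$. So either $u\equiv Xu$ or $Xu\equiv0$. We call $u$ an edge mode in the first case and a bulk mode in the second.

Since $z=(h\lambda)^{2m}$, \eqref{trace} reads
$$\lambda^{-1}\|u\|^2_{L^2(Y)}=c\,\gamma^{-1/2m}\|u_e\|^2+o(1).$$
Thus for large $\lambda$ the class of $u$ does not depend on the choice of $n$. It is constant on each eigenspace, because the complex unit sphere is connected. Take $n$ to be the integer nearest to $\lambda$. Then (i) follows from the first assertion of Lemma~\ref{split} and interior elliptic regularity, and (ii) follows by restricting $Xu\equiv0$ to $Y$.

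\emph{Step 4. Counting edge modes.} Write $H=h^{2m}L_t$ and $Q=\gamma(t)(h^2\Delta_Y)^m$. Let $N_e(\epsilon)$ be the number of edge eigenvalues of $H$ in $[1-\epsilon,1+\epsilon]$, and let $N_Q(\epsilon)$ be the number of eigenvalues of $Q$ there. We claim that for each small $\epsilon$ and all large $n$,
\begin{equation}\label{count}
N_e(\epsilon)\le N_Q(\epsilon+C\epsilon^2),\qquad N_Q(\epsilon)\le N_e(\epsilon+C\epsilon^2),
\end{equation}
where $C$ does not depend on $\epsilon$. To see this, define $T:L^2(Y)\to H^m(\Omega)$ by
$$T=\psi_1(x)\,\Op_h\big(\chi_2(|\eta|)\,e\big)\,\chi_1(h\sqrt{\Delta_Y}).$$
Since $e$ decays exponentially, $\|xTg\|_+=O(h)\|g\|$. The symbol calculus and \eqref{freeze} give
\begin{equation}\label{T}
T^*T=\chi_1^2+O(h),\qquad XT=T\chi_1+O(h),\qquad HT=TQ+O(h).
\end{equation}
The first two errors are measured in $L^2$, and the last from $L^2(Y)$ to $\|\cdot\|_-$.

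Let $u$ be a unit vector in the span of the modes counted by $N_e(\epsilon)$. There are $O(h^{-d})$ of these modes, so the $O(h^\infty)$ bounds for them hold also for $u$. In particular $u\equiv Xu$ and $\|xXu\|_+=o(1)$. As $\|(H-1)u\|\le\epsilon$, we obtain $\|(A_t-1)Xu\|_-\le C\epsilon+o(1)$. By \eqref{perp} with $z_1=1$,
$$\|f\|^2-|\langle f,e\rangle|^2\le C\|(a_t-1)f\|_{V^*}^2,$$
so Lemma~\ref{garding} gives $\|T^*u\|^2\ge1-C\epsilon^2-o(1)$. On the other hand \eqref{T} gives $\|(Q-1)T^*u\|\le\epsilon+O(h)$. The minimax principle for $(Q-1)^2$ yields the first inequality in \eqref{count}.

Conversely, let $g$ be a unit vector in the spectral subspace $|Q-1|\le\epsilon$, and let $w=Tg$. By \eqref{T},
$$\|w\|=1+O(h),\qquad w=Xw+O(h),\qquad\|(H-1)w\|_-\le\epsilon+O(h).$$
Let $\Pi_e$ and $\Pi_b$ be the projections onto the edge and bulk modes with $|z-1|\le\delta/4$. Since $X\Pi_b=O(h^\infty)$, we have $\|\Pi_bw\|=O(h)$. Also $\|(1-\Pi_e-\Pi_b)w\|\le C\epsilon+O(h)$. Therefore $\|\Pi_ew\|\ge1-C\epsilon-O(h)$. Since $\Pi_e$ is uniformly bounded from $\|\cdot\|_-$ to $L^2$, \eqref{T} gives $\|(H-1)\Pi_ew\|\le\epsilon+O(h)$. The minimax principle on the range of $\Pi_e$ yields the second inequality.

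By \eqref{count} and Weyl's law on $Y$, we have $N_e(\epsilon)=(1+O(\epsilon))N_Q(\epsilon)$ for large $n$. The same then holds for all small real $h$, since rounding $1/h$ to an integer rescales the eigenvalues by $1+O(h)$. Summing over adjacent intervals in geometric progression, and letting $\epsilon\to0$, we obtain (iii). This proves Theorem~\ref{strong}. \qed

\section*{Appendix. Rayleigh waves}
We now apply the argument to a homogeneous isotropic solid $\Omega\subset\RR^3$ with Poisson ratio $\nu\in(-1,1/2)$. Normalize the density and the shear modulus to be $1$. The square of the pressure wave speed is then $t=(2-2\nu)/(1-2\nu)\in(4/3,\infty)$. With $\Def u$ the symmetric part of $\nabla u$, put
$$q_t(u)=2\|\Def u\|^2+(t-2)\|\dv u\|^2,\qquad u\in H^1(\Omega;\CC^3).$$
Thus $m=1$ and $d=\ell=3$. Let $L_{t,\beta}$ be the operator of the form $q_t(u)+\beta\|u\|^2_{L^2(Y)}$. The surface is traction-free when $\beta=0$, and is held by an elastic support of stiffness $\beta$ when $\beta>0$. Here $\gamma(t)$ is the square of the Rayleigh speed, and the edge modes of Section~\ref{var} are Rayleigh modes.

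\begin{theorem}\label{rayleigh}
Let $\Omega\subset\RR^3$ be any bounded domain with smooth boundary.
\begin{itemize}
\item[(a)] For every $\nu\in(-1,1/2)$, the spectrum of $L_{t,\beta}$ splits for all $\beta\in\RR$ outside a set of Hausdorff dimension zero.
\item[(b)] The spectrum of $L_{t,0}$ splits for all $\nu\in(-1,-2/7)$ outside a set of Hausdorff dimension zero.
\end{itemize}
In both cases the number of Rayleigh eigenvalues up to $\lambda^2$ is asymptotic to $|\partial\Omega|\lambda^2/(4\pi\gamma)$.
\end{theorem}

\begin{remark}
The traction-free problem with $\nu\ge-2/7$, which includes the usual materials, is not settled here. In that range a bulk eigenvalue may move with $\nu$ at the same speed as a Rayleigh eigenvalue.
\end{remark}

We first need the counterpart of Lemma~\ref{konenkov}.

\begin{proposition}\label{lame}
The form $q_t$ satisfies {\rm (H1)} and {\rm (H2)}. Moreover $\gamma'/\gamma>1/t$ when $t<18/11$, that is, when $\nu<-2/7$.
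\end{proposition}

\begin{proof}
The integrand is at least $\min(2,3t-4)|\Def u|^2$. Coercivity on $\Omega$ is therefore Korn's inequality. On the half-line, each component of $f'$ is a multiple of a strain component plus $O(|\eta||f|)$, which gives coercivity there. Integration by parts gives
\begin{equation}\label{curl}
q_t(u)=\|\curl u\|^2+t\|\dv u\|^2\ge\|\nabla u\|^2,\qquad u\in H_0^1,
\end{equation}
and likewise on $V_0$. This proves (H1).

Any eigenvalue $z$ of $a_t$ is positive, since a decaying field with zero strain vanishes. For $\eta=0$ no solution decays. Take $|\eta|=1$. The component of $f$ orthogonal to $\eta$ and the normal solves $-f''+f=zf$ with $f'(0)=0$, so it is zero. In the remaining plane, with tangential coordinate $y_1$, the decaying solutions are spanned by
$$\nabla e^{iy_1-\sqrt{1-z/t}\,r}\ \ (\text{if }z<t),\qquad\nabla^\perp e^{iy_1-\sqrt{1-z}\,r}\ \ (\text{if }z<1).$$
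The first has nonzero shear traction, so no $z\ge1$ is an eigenvalue. For $z<1$ there is a traction-free combination, unique up to a scalar, exactly when Rayleigh's equation holds:
\begin{equation}\label{Req}
(2-z)^4=16(1-z)(1-z/t).
\end{equation}
The difference of the two sides, divided by $z$, is a cubic that is concave on $[0,1]$, negative at $0$ and positive at $1$. So there is exactly one root $\gamma\in(0,1)$. For general $\eta$, the eigenfunction is a combination of $\eta/|\eta|$ and the unit normal, with coefficients depending only on $t$, $|\eta|$ and $r$. It is therefore globally smooth. It does not lie in $V_0$, because $\gamma<1$, so $c(t)>0$. This proves (H2).

By \eqref{Req}, $\gamma/t=\Phi(\gamma)$, where
$$\Phi(\gamma)=1-\frac{(2-\gamma)^4}{16(1-\gamma)},\qquad\Phi'(\gamma)=\frac{(2-\gamma)^3(2-3\gamma)}{16(1-\gamma)^2}.$$
Differentiating this relation shows that $\gamma'\ne0$, and then $\gamma'>0$ since $\partial_ta_t\ge0$. Hence $(\gamma/t)'>0$ exactly when $\gamma<2/3$. As $\Phi(2/3)=11/27$, this means $t<18/11$.
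\end{proof}

\begin{proof}[Proof of Theorem~\ref{rayleigh}]
By Proposition~\ref{lame}, the results of Section~\ref{parts} apply to $L_{t,0}$. They also apply to $L_{t,\beta}$, uniformly for bounded $\beta$. Indeed, on the cylinder the additional term in the rescaled form is $h\beta\int_Y|w(y,0)|^2dy$. It commutes with every cutoff and is $O(h)$ from $\|\cdot\|_+$ to $\|\cdot\|_-$. So \eqref{coercive}, \eqref{freeze} and \eqref{comm} are unchanged for small $h$.

Steps 2--4 of Section~\ref{proof} need from Step 1 only that the functions \eqref{F} are monotone, with slope bounded below in absolute value by a fixed power of $h$. We verify this in each case.

For (b), take $t_0<18/11$ and define $M_t$ by \eqref{M}. Now $q'(u)=\|\dv u\|^2$. By \eqref{curl} and \eqref{quasi},
$$0\le h^2q'(u_0)\le t^{-1}h^2q_t(u_0)=t^{-1}z\|u_b\|^2+o(1).$$
Given $\epsilon>0$, \eqref{mudot} therefore shows that $-\epsilon\le\tilde\mu_j'\le t_0^{-1}+\epsilon$ when $\delta$ is small and $n$ is large. Thus $F_{jk}'\le t_0^{-1}+2\epsilon-v$. By Proposition~\ref{lame} this is a negative constant for small $\epsilon$. The change of variable from $t$ to $\nu$ preserves Hausdorff dimension.

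For (a), fix $t=t_0$ and let $\beta$ vary in a compact interval. Put
$$v=c(t_0)\gamma(t_0)^{-1/2},\qquad s(\beta)=hv\beta,\qquad M_\beta=h^2L_{t_0,\beta}-s(\beta)X.$$
Then $|s|\le\delta/4$ for large $n$. By \eqref{HF} and \eqref{trace}, an eigenvalue of $M_\beta$ in $[1-\delta,1+\delta]$ satisfies
$$\partial_\beta\mu_j=h\big(h\|u\|^2_{L^2(Y)}-v\langle Xu,u\rangle\big)=h\big(O(\delta)+o(1)\big).$$
Hence $\partial_\beta F_{jk}\le-hv/2$ for small $\delta$ and large $n$. Steps 2--4, with $\beta$ as the parameter, now give the result.
\end{proof}

\end{document}
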